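\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newcommand{\T}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\title[Output sum of transducers along polynomials and primes]{Output sum of transducers along polynomials and primes: Limit laws and periodic fluctuation}
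\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Heuberger, Kropf and Prodinger found the mean, the variance and the limit law of the output sum of a transducer that reads the digits of a random integer. We extend their theorem to the input $P(n)$, where $P$ is an integer polynomial of any degree and $n$ is a random integer or a random prime up to $N$. Nothing is assumed about the base or the connectivity of the transducer.

The mean and the variance are obtained up to their periodic fluctuations, and the distribution is approximated by a Gaussian mixture at the optimal rate. For integer outputs, we also prove a local limit theorem. The main tool bounds a product of functions of short digit blocks of $P(n)$ by a Gowers norm of a single factor.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T(y)$ be the sum of the labels written by a finite transducer while it reads the $q$-ary digits of $y$. Digit sums, block counts, Hamming weights and real automatic sequences all have this form. Heuberger, Kropf and Prodinger \cite[Theorem~1]{HKP} described the distribution of $\T(n)$ for a random integer $n<N$. Later work \cite{HKP2,HK} refined the expansion of the mean and extended it to regular sequences, still averaging over all integers.

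In this article, the input is $P(n)$ for a polynomial $P$ of degree $d$, and $n$ may be restricted to primes. The input then has $d$ times as many digits as $n$, and the state of the transducer may depend on all digits read so far. Already the parity of the digit sum leads to Gelfond's third problem \cite{Gelfond}. With $\cL=\log_qP(N)$, we prove the following for every transducer.
\begin{itemize}
\item The expected value is $e_{\T,P}\cL+\Psi_1(\cL)+o(1)$ with a periodic, H\"older continuous function $\Psi_1$. The variance has a similar expansion or is of order $\cL^2$ (Theorem~\ref{thm:main}).
\item In the non-degenerate case, the distribution function is within $O(\cL^{-1/2})$ of that of an explicit Gaussian mixture (Theorem~\ref{thm:main}).
\item If, in addition, the outputs are integers, the probability of each single value is determined up to $O(\cL^{-1})$ (Theorem~\ref{thm:local}).
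\end{itemize}

The closest earlier results concern special transducers or special polynomials.
\begin{itemize}
\item Bassily and K\'atai \cite{BK} proved a central limit theorem for $q$-additive functions along $P(n)$ and $P(p)$. Peter \cite{Peter} found the fluctuation of the mean digit sum along polynomials. In both cases, each summand depends on one digit only.
\item Mauduit and Rivat treated the digit sum in residue classes along squares \cite{MR1} and primes \cite{MR2}. Large bases are covered for polynomials by \cite{DMR2}, and large prime bases for squares of primes by \cite{DR}. Spiegelhofer \cite{Sp2} settled the Thue--Morse sequence along cubes.
\item Frequencies of letters in automatic sequences along primes and squares were studied by M\"ullner \cite{Mu} and by Adamczewski, Drmota and M\"ullner \cite{ADM}. Automatic sequences are the transducers whose transitions all have output $0$.
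\item Drmota, Mauduit and Rivat \cite{DMR1} proved a local limit theorem for the digit sum of primes, with error $O(\cL^{-1+\eps})$. M\"ullner and Shubin \cite{MS} extended the asymptotic formula to two bases, a direction not pursued here.
\end{itemize}

M\"ullner and Shubin \cite[end of Section~1]{MS} also report a very recent preprint that claims a full solution of Gelfond's third problem, together with analogues of their theorems on primes in automatic sets. We have not seen that preprint and do not use it. Gelfond's statement follows from our estimates (Corollary~\ref{cor:digits}), but we claim no priority for it, and the methods may overlap. Our subject is the unbounded quantity $\T(P(n))$, whose moments and limit laws are not determined by equidistribution to fixed moduli.

The proof builds on Spiegelhofer's elimination of digits \cite{Sp1,Sp2}: windows of digits are removed by Diophantine approximation and the Cauchy--Schwarz inequality until a Gowers norm is left. To reach every degree, we lower the degree on one window at a time, on ever shorter progressions. Random dilations prevent this process from also removing the window that provides the cancellation. We then use the structure theorem of Byszewski, Konieczny and M\"ullner \cite{BKM} and, in the spirit of \cite{BK}, compare moments with those of a model. The results of \cite{HKP} apply to this model.

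Section~\ref{sec:results} states the theorems. They are proved in Sections~\ref{sec:elim} to~\ref{sec:local}.

\section{Results}\label{sec:results}

\subsection{Notions}
Fix $q\ge2$. A \emph{transducer} $\T$ is finite, complete, deterministic and subsequential, with input alphabet $\{0,\dots,q-1\}$ and real outputs. It reads the expansion of $y$ from the least significant digit, without leading zeros. The number $\T(y)$ is the sum of the outputs of the transitions and the final output of the last state.

The \emph{final components} $\cC_j$ are the strongly connected components that no transition leaves. Starting anywhere in $\cC_j$, the output sum on $w$ independent uniform digits has mean $a_jw+O(1)$ and variance $b_jw+O(1)$. The constants $a_j$ and $b_j$ are computed from a dominant eigenvalue in \cite[Section~2.3]{HKP}.

Let $P\in\Z[x]$ have degree $d\ge1$ and leading coefficient $p_d$, with $P(n)\ge0$ for $n\ge1$. The sample space $\Omega_N$ is either $\{1,\dots,N\}$ (\emph{integer case}) or the set of primes up to $N$ (\emph{prime case}). We put
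\[
L=\log_qN,\qquad \cL=\log_qP(N)=dL+O(1).
\]
Let $z$ be Haar distributed on the $q$-adic integers $\Z_q$ in the integer case, and on $\Z_q^\times$ in the prime case. Let $\lambda_j$ be the probability that the digits of $P(z)$ lead from the initial state to $\cC_j$. From now on, $j$ runs only over the components with $\lambda_j>0$. We will see that $\sum_j\lambda_j=1$. Set
\[
e_{\T,P}=\sum_j\lambda_ja_j,\qquad v_{\T,P}=\sum_j\lambda_jb_j .
\]
We write $\Phi_{\mu,\sigma^2}$ and $\varphi_{\mu,\sigma^2}$ for the normal distribution function and density.

\subsection{Moments and Limiting Distribution}

\begin{theorem}\label{thm:main}
Let $\T$ and $P$ be as above, and let $n$ be uniformly distributed on $\Omega_N$. There are $\xi>0$ and a periodic, H\"older continuous function $\Psi_1$ such that
\[
\E\,\T(P(n))=e_{\T,P}\cL+\Psi_1(\cL)+O(R_N),
\]
where $R_N=N^{-\xi}$ in the integer case and $R_N=1/\log N$ in the prime case.

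If all $b_j$ are positive, then, uniformly in $x\in\R$,
\[
\PP\bigl(\T(P(n))\le x\bigr)=\sum_j\lambda_j\Phi_{a_j\cL,\,b_j\cL}(x)+O\bigl(\log^{-1/2}N\bigr).
\]

If the $a_j$ are not all equal, the variance has order $\log^2N$. If they are equal, then
\[
\V\,\T(P(n))=v_{\T,P}\cL-\Psi_1^2(\cL)+\Psi_2(\cL)+O(R_N)
\]
with a periodic, continuous function $\Psi_2$. In that case, $(\T(P(n))-e_{\T,P}\cL)/\sqrt{\cL}$ converges in distribution to the mixture, with weights $\lambda_j$, of centered and possibly degenerate Gaussians with variances $b_j$.
\end{theorem}

\begin{remark}
For $P(x)=x$ in the integer case, this is the one-dimensional case of \cite[Theorem~1]{HKP}, except that we specify neither $\xi$ nor the integer period of the fluctuations. Inputs of higher dimension are not treated here.
\end{remark}

\begin{example}
By \cite{HKP}, the abelian complexity $\rho$ of the paperfolding sequence is computed by a transducer with $a_1=\frac8{13}$, $b_1=\frac{432}{2197}$ and one final component. So $\rho(p^5)$, for a random prime $p\le N$, is asymptotically normal with mean $\sim\frac{40}{13}\log_2N$ and variance $\sim\frac{2160}{2197}\log_2N$.
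\end{example}

\subsection{Local Limit Law}

\begin{theorem}\label{thm:local}
Assume that all outputs are integers and all $b_j$ are positive. There is an integer $\Delta\ge1$ such that, uniformly in $h\in\Z$,
\[
\PP\bigl(\T(P(n))=h\bigr)=\Delta\sum_j\pi_j(h)\,\varphi_{a_j\cL,\,b_j\cL}(h)+O\Bigl(\frac1{\log N}\Bigr).
\]
Here $\pi_j(h)$ is the probability that the path ends in $\cC_j$ and $\T(P(n))\equiv h\pmod\Delta$.
\end{theorem}

Each $\pi_j(h)$ is the mean of an automatic sequence along $P$. By Theorem~\ref{thm:main}, it is a periodic function of $\cL$ up to $O(R_N)$. Theorem~\ref{thm:local} also shows that the rate $\log^{-1/2}N$ in Theorem~\ref{thm:main} cannot be improved.

\begin{corollary}\label{cor:digits}
Let $s_q$ be the $q$-ary sum of digits, $a=(q-1)/2$ and $b=(q^2-1)/12$. In both cases, uniformly in $h\in\Z$,
\[
\PP\bigl(s_q(P(n))=h\bigr)=(q-1)\,\PP\bigl(P(n)\equiv h\bmod (q-1)\bigr)\,\varphi_{a\cL,\,b\cL}(h)+O\Bigl(\frac1{\log N}\Bigr).
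\]
For fixed $m$ coprime to $q-1$, we have $\PP(s_q(P(n))\equiv h\bmod m)=1/m+O(N^{-\xi})$ for some $\xi>0$.
\end{corollary}

\subsection{Block Products}
Let $\ell=dL+O(1)$ be the least integer with $P(n)<q^\ell$ for all $1\le n\le4N$. For $i<i'$, the \emph{block} $[i,i')$ of an integer $y$ has the value $\floor{y/q^i}\bmod q^{i'-i}$. Partition $[0,\ell)$ into blocks, choose for each block a function of its value that is bounded by $1$, and multiply these functions. We call the result a \emph{block product}. Its \emph{width} is the largest block length.

A factor on a block of length $w$ is a function $f$ on $\Z/q^w\Z$. Its Gowers norm is given by
\[
\|f\|_{U^k}^{2^k}=\E_{v,h_1,\dots,h_k}\prod_{\omega\in\{0,1\}^k}\mathsf C^{|\omega|}f(v+\omega\cdot h),
\]
where $\mathsf C$ denotes complex conjugation.

\begin{theorem}\label{thm:blocks}
For $0<\kappa\le1/4$, there are $k\ge2$ and $\eta,c,C>0$, depending only on $\kappa$, $P$ and $q$, with the following property. Let $F$ be a block product of width at most $\eta L$. Let $F_*$ be its factor on a block whose upper end $i_*$ satisfies $\kappa L\le i_*\le(d-\kappa)L$. Then
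\[
\Bigl|\sum_{n\le N}F(P(n))\Bigr|+\Bigl|\sum_{p\le N}F(P(p))\log p\Bigr|\ll NL^C\bigl(\|F_*\|_{U^k}^{c}+N^{-c}\bigr).
\]
\end{theorem}

\section{Digit Elimination --- Proof of Theorem~\ref{thm:blocks}}\label{sec:elim}

After some preliminaries, we reduce the theorem to a statement about one random polynomial. We then build a random box on which every factor far from $F_*$ is independent of some coordinate, and remove these factors.

Throughout, $N$ is large, $[X]=\{1,\dots,\floor X\}$ and $e(x)=\exp(2\pi\ii x)$. By $\|x\|$ we mean the distance to $\Z$, or its maximum over the coordinates of a vector. The positive constants $c$ and $C$ may change from line to line. They and the implied constants may depend on all fixed parameters, but not on $N$, $F$ or $i_*$.

\subsection{Preliminaries}
We use the Erd\H os--Tur\'an and Koksma inequalities \cite{KN} and the following known facts.

\smallskip\noindent
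(W) \emph{Weyl's inequality} \cite[Proposition~4.3, Theorem~8.6 and erratum]{GT}. Let $\phi=\sum_\nu\phi_\nu x^\nu$ be a real polynomial of bounded degree in a bounded number of variables, and let $0<\delta<1/2$. Suppose that all $X_r\ge\delta^{-C}$ and that the mean of $e(\phi)$ on $\prod_r[X_r]$ has modulus at least $\delta$. Then some $l\in[\delta^{-C}]$ satisfies $\|l\phi_\nu\|\le\delta^{-C}\prod_rX_r^{-\nu_r}$ for all $\nu\ne0$.

\smallskip\noindent
(R) \emph{Recurrence} (see \cite{May}). Given $n,j\ge1$, there is $c>0$ such that for all large $H$ and all $\Gamma\in\R^n$, some $D\in[H]$ satisfies $\|D^j\Gamma\|\le H^{-c}$.

\smallskip\noindent
(CS) \emph{Cauchy--Schwarz inequalities} (see \cite{TV}). If $|f_a|\le1$ and $f_a(x_1,\dots,x_k)$ does not depend on $x_a$, then
\[
\Bigl|\E_xG(x)\prod_af_a(x)\Bigr|^{2^k}\le\E_{x^0,x^1}\prod_{\omega\in\{0,1\}^k}\mathsf C^{|\omega|}G(x_1^{\omega_1},\dots,x_k^{\omega_k}).
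\]
If the $2^k$ copies of $f$ in the definition of $\|f\|_{U^k}^{2^k}$ are replaced by arbitrary translates of $f$, the modulus does not increase. Finally, the Fourier transform of an interval $I$ in a cyclic group has bounded $\ell^{4/3}$-norm, so $|\E_v1_I(v)f(v)|\ll\|f\|_{U^2}$.

\begin{lemma}\label{lem:random}
Let $\tau$ be a real random variable with $|\E e(l\tau)|\le1/R$ for $l\in[R]$. Then
\[
\E\sup_\phi\bigl|\E_{b\in[R]}e(\phi(b))\bigr|\ll R^{-c},
\]
where $\phi$ runs over the real polynomials of degree at most $d$ with linear coefficient $\tau$.
\end{lemma}
\begin{proof}
By the Erd\H os--Tur\'an inequality, the probability that $\|l\tau\|\le R^{-1/2}$ for some $l\in[R^{1/4}]$ is $O(R^{-1/4})$. Outside this event, apply (W).
\end{proof}

\begin{lemma}\label{lem:vaughan}
Let $|f|\le1$, $2\le U_0\le N^{1/6}$ and $N^{-1/2}\le\delta\le1$. Suppose that
\begin{equation}\label{eq:box}
\Bigl|\sum_{u\le U}\sum_{v\le V}\alpha_u\beta_vf(uv)\Bigr|\le\delta N
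\end{equation}
whenever $U\le V$, $UV\le2N$ and $|\alpha_u|,|\beta_v|\le1$, with $\beta_v=1$ if $U<U_0$. Then $\sum_{p\le N}f(p)\log p\ll\delta^{1/2}NL^C$.
\end{lemma}
\begin{proof}
Apply Vaughan's identity \cite[Section~13.4]{IK} with both parameters equal to $U_0$. Up to $O(\sqrt N)$, this gives three sums $\sum_{uv\le N}\alpha_u\beta_vf(uv)$ with coefficients $O(L)$. In two of them, $u\le U_0^2$ and $\beta_v$ is $1$ or $\log v$. In the third, $u,v>U_0$.

Split the range of $u$ into $O(L\delta^{-1/2})$ intervals $[u_0,(1+\delta^{1/2})u_0)$, and replace $v\le N/u$ by $v\le N/u_0$. This adds $O(\delta^{1/2}NL)$ terms. Remove $\log v$ by partial summation. Every resulting sum either has $O(U_0^3)$ terms or is bounded by \eqref{eq:box}, after normalizing the coefficients and possibly exchanging $u$ and $v$.
\end{proof}

\subsection{Reduction to a Random Polynomial}
Put $\gamma=\kappa/(20d)$. Let $U\le V$ be positive integers with $N^{1-\gamma}\le UV\le2N$. Let $u,u'\in[U]$ and $v\in[V]$ be independent and uniform, and define
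\[
Q(v)=\begin{cases}P(uv)&\text{if }U<N^\gamma,\\ P(uv)+q^\ell P(u'v)&\text{otherwise.}\end{cases}
\]

\begin{proposition}\label{prop:core}
There are $k$, $\eta$ and $c$ such that the following holds. Let $F$ be a block product of width at most $\eta L$, on $[0,\ell)$ in the first case and on $[0,2\ell)$ in the second. With $F_*$ as in Theorem~\ref{thm:blocks},
\[
\E_{u,u'}\bigl|\E_vF(Q(v))\bigr|\ll\|F_*\|_{U^k}+\frac{N^{1-c}}{UV}.
\]
\end{proposition}

This implies Theorem~\ref{thm:blocks}. The sum over the integers is the case $U=1$. For primes, we check \eqref{eq:box} with $f=F\circ P$, $U_0=N^\gamma$ and $\delta\ll\|F_*\|_{U^k}^{1/2}+N^{-c}$. This is trivial if $UV<N^{1-\gamma}$, and immediate from the proposition if $U<N^\gamma$. Otherwise, the Cauchy--Schwarz inequality in $v$ leads to $F(P(uv))\overline{F(P(u'v))}$, which is a block product evaluated at $Q(v)$.

The next lemma controls carries.

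\begin{lemma}\label{lem:carry}
Fix $0<\mu<1$. If $i$ is an end point of a block of $F$ and $q^i\ge N^\mu$, then $\PP(\|Q(v)/q^i\|\le N^{-\mu})\ll N^{1-c}/(UV)$.
\end{lemma}
\begin{proof}
First let $i\le\ell$. By the divisor bound, it suffices to show that $\|P(n)/q^i\|\le N^{-\mu}$ for only $O(N^{1-c})$ integers $n\le2N$. If $q^i\le N^{d-\mu/(2d)}$, this follows from (W) and the Erd\H os--Tur\'an inequality, as $\|lp_d/q^i\|\ge q^{-i}$ for $l\in[N^{\mu/2}]$. Otherwise, there are $O(N^{\mu/(2d)})$ relevant multiples of $q^i$, and each accounts for $O(N^{1-\mu/d})$ values of $n$.

If $\ell<i\le\ell+\mu L/2$, the event implies $\|P(uv)/q^\ell\|\le N^{-\mu/2}$. For larger $i$, it implies $\|P(u'v)/q^{i-\ell}\|\le2N^{-\mu/2}$. Both events are covered by the first part.
\end{proof}

\subsection{Frames}
Let $\Xi(\mu)$ be the set of \emph{non-zero} numbers
\[
tq^{-i_*}+t'q^{-i}\qquad(t,t',i\in\Z,\ i\ge0,\ 0<|t|\le N^\mu,\ |t'|\le N^\mu).
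\]
Let $\Xi_0(\mu)$ be the subset obtained with $t'=0$.

\begin{definition}
A \emph{frame} consists of random integers $y,h_1,\dots,h_k$, defined jointly with $u$ and $u'$, together with deterministic \emph{labels} $d_a\in\{0,\dots,d\}$ and sets of positions $I_a\subseteq[2\ell]$ for $a\in[k]$. Write
\[
\Phi(x)=Q(y+h\cdot x)=\sum_\nu\Phi_\nu x^\nu,
\]
and let $\sigma_a$ be the coefficient of the monomial $x_a$. The frame has \emph{quality} $\mu$ if the following hold.
\begin{itemize}
\item[(F1)] For each $x\in\Z^k$ with all $|x_a|\le N^\mu$, the laws of $(u,u',y+h\cdot x)$ and $(u,u',v)$ differ by at most $N^{-\mu}$ in total variation.
\item[(F2)] $|\E e(\xi\sigma_a)|\le N^{-\mu}$ for all $\xi\in\Xi(\mu)$ if $d_a\ge1$, and for all $\xi\in\Xi_0(\mu)$ if $d_a=0$.
\item[(F3)] $\|\Phi_\nu/q^i\|\le N^{-\mu}$ holds surely whenever $i\in I_a$ and $\nu_a>d_a$.
\end{itemize}
\end{definition}

By (F3), the digits just below a position in $I_a$ behave like those of a polynomial of degree at most $d_a$ in $x_a$. Our aim is to bring all labels down to $0$. Condition (F2) protects the position $i_*$ while we do so. The quality may always be decreased, and any variable may be dropped by setting it to $0$.

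\begin{lemma}\label{lem:initial}
Let $y\in[V]$ and $h_1\in[VN^{-\gamma}]$ be uniform and independent of each other and of $u,u'$. With $d_1=d$ and any $I_1$, this is a frame whose quality is a positive constant.
\end{lemma}
\begin{proof}
Condition (F3) is empty, and (F1) holds for $\mu\le\gamma/3$.

For (F2), put $\beta=(d+3)\gamma\le\kappa/5$. We claim that
\begin{equation}\label{eq:sep}
\|\xi\|\ge\tfrac12q^{-i_*}N^{-\beta}\qquad(\xi\in\Xi(\beta)).
\end{equation}
If $i\le i_*$, then $\xi\in q^{-i_*}\Z$. Moreover $\xi\notin\Z$, because otherwise $q^{i_*-i}\mid t$ and $0<|\xi|\le2N^{2\beta}q^{-i_*}<1$. If $i>i_*$, then $|\xi|<1/2$. Either $q^{i-i_*}\ge2N^\beta$ and $|\xi|\ge q^{-i_*}/2$, or we use $|\xi|\ge q^{-i}$. This proves \eqref{eq:sep}.

Now suppose that $|\E e(\xi h_1Q'(y))|>N^{-\mu}$ for some $\xi\in\Xi(\mu)$, where $\mu$ is small. The coefficient of $h_1y^{d-1}u^d$ in the phase is $dp_d\xi$. Apply (W) in $(h_1,y,u,u')$ if $U\ge N^\gamma$, and in $(h_1,y)$ for a suitable fixed $u$ otherwise. In both cases, we get $l\in[N^{(d+2)\gamma}]$ with $\|l\xi\|\le N^{-d+(2d+2)\gamma}$. As $l\xi\in\Xi(\beta)$ and $q^{i_*}\le N^{d-\kappa}$, this contradicts \eqref{eq:sep}.
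\end{proof}

The following lemma is the central step. It trades one variable for boundedly many variables with a smaller label.

\begin{lemma}\label{lem:step}
Consider a frame of quality $\mu$ with $k$ variables, an index $a$ with $d_a=j\ge1$, and $0<\eps\le\mu/(10d)$. If $j=1$, assume that $|i-i_*|\ge\eps L$ for all $i\in I_a$. There are $K$ and $\mu'>0$, depending only on $d,k,\mu,\eps$, and random integers $b,s,D_1,\dots,D_K\in[N^\eps]$ such that the substitution
\[
x_a\mapsto b\Bigl(s+\sum_{r=1}^KD_rx_{a,r}\Bigr),\qquad x_{a'}\mapsto bx_{a'}\quad(a'\ne a)
\]
gives a frame of quality $\mu'$. The variables $x_{a,r}$ have label $j-1$, and their sets $I_{a,r}$ partition $I_a$. The other variables keep their labels and sets. The integer $b$ is independent of $u$, $u'$ and the old frame.
\end{lemma}
\begin{proof}
Put $R=N^\eps$ and $n=(d+1)^k$. Let $c_1\le1/2$ be an admissible exponent in Lemma~\ref{lem:random}, and $c_2\le1$ one in (R) for dimension $n$ and powers up to $d$. Set
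\[
T=R^{c_1/(4n)},\qquad H=T^{1/(4d+12)},\qquad\rho=H^{-c_2}.
\]
Partition $I_a$ into a fixed number $K$ of sets $I_{a,r}$ of diameter at most $\frac12\log_q(1/\rho)$, some of which may be empty. Let $b$ and $s$ be uniform on $[R]$, independent of each other and of everything so far.

If $I_{a,r}$ is empty, take $D_r=1$. Otherwise, put $i_r=\max I_{a,r}$ and
\[
\Gamma_r=\bigl(b^{|\nu|}\Phi_\nu/q^{i_r}\bigr)_{\nu:\,\nu_a=j}\pmod 1.
\]
Choose $D_r=D\in[H]$ with probability $p_D(\Gamma_r)$, where $p_D(\Gamma)$ is proportional to $\max(0,\min(1,2-\|D^j\Gamma\|/\rho))$. By (R), these weights have sum at least $1$. Hence $p_D$ has Lipschitz constant $O(H^{d+2})$, and $\|D_r^j\Gamma_r\|\le2\rho$. Note that $s$ is independent of the $D_r$. We verify the three conditions for a sufficiently small $\mu'$.

\emph{Condition (F1).} Given everything except $s$, replacing $s+\sum_rD_rx_{a,r}$ by $s$ costs $O(HN^{\mu'}/R)$ in total variation. After this replacement, the substituted values are at most $N^\mu$ in modulus and independent of $u$, $u'$ and the old frame. So the old condition (F1) applies.

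\emph{Condition (F3).} The new coefficients are integer combinations of the old ones, with multipliers $O(N^{2d\eps})=O(N^{\mu/5})$. This settles the variables $a'\ne a$. For $i\in I_{a,r}$, it also settles all contributions from $\Phi_\nu$ with $\nu_a>j$. The only other contributions to monomials of degree at least $j$ in $x_{a,r}$ are the numbers $D_r^jb^{|\nu|}\Phi_\nu$ with $\nu_a=j$. They satisfy
\[
\|D_r^jb^{|\nu|}\Phi_\nu/q^i\|\le2\rho q^{i_r-i}\le2\rho^{1/2}.
\]

\emph{Condition (F2).} For every old index $a'$, including $a$, let $\tau_{a'}(b)$ be $b$ times the partial derivative $\partial_{a'}\Phi$ at the point with $x_a=bs$ and all other coordinates $0$. As a polynomial in $b$, it has degree at most $d$ and linear coefficient $\sigma_{a'}$.

For $a'\ne a$, the new linear coefficient is $\tau_{a'}(b)$. Here the claim follows from Lemma~\ref{lem:random} and the old condition (F2).

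The new linear coefficient of $x_{a,r}$ is $D_r\tau_a(b)$. The case $I_{a,r}=\emptyset$ is as before. Otherwise,
\[
\E e(\xi D_r\tau_a(b))=\sum_{D\le H}\E\,p_D(\Gamma_r)e(\xi D\tau_a(b)).
\]
Replace each $p_D$ by its Fej\'er mean of degree $T$ in every variable. The total error is $O(H^{d+3}T^{-1/2})=O(T^{-1/4})$. We are left with $O(HT^n)$ terms
\[
\E e\bigl(\mathbf t\cdot\Gamma_r+\xi D\tau_a(b)\bigr),
\]
with coefficients bounded by $1$ and integer vectors $\mathbf t$ with entries bounded by $T$. The phase is a polynomial in $b$. We determine its linear coefficient $\xi'\sigma_a$.

If $j\ge2$, all entries of $\Gamma_r$ contain $b^2$, so $\xi'=D\xi\in\Xi(\eps)$. If $j=1$, the new label is $0$, so we only need $\xi=tq^{-i_*}$. Then $\xi'=Dtq^{-i_*}+t'q^{-i_r}$, where $t'$ is an entry of $\mathbf t$. This number is non-zero because $Dt\ne0$ and $|Dt|,|t'|<N^\eps\le q^{|i_r-i_*|}$. So again $\xi'\in\Xi(\eps)$.

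Thus $l\xi'\in\Xi(\mu)$ for all $l\in[R]$. By the old condition (F2) and Lemma~\ref{lem:random}, each term is $O(R^{-c_1})$. Since $HT^nR^{-c_1}\le T^{-1/4}$, the proof is complete.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:core}}
\emph{Step 1: Linearization near $i_*$.}
Start from Lemma~\ref{lem:initial} with $I_1=\{i_+\}$. Apply Lemma~\ref{lem:step} $d-1$ times, each time keeping only the variable whose set contains $i_+$. We get a frame with one variable, of label $1$. Its quality $\mu_1\le\gamma$ does not depend on $i_+$, so we may choose $i_+=i_*+\floor{\mu_1L/4}$. Let $Z$ be the set of positions $i$ with $|i-i_*|\le\mu_1L/4$. For $\mu=\mu_1/2$, we then have
\begin{equation}\label{eq:linear}
\|\Phi_\nu/q^i\|\le N^{-\mu}\qquad(|\nu|\ge2,\ i\in Z).
\end{equation}
Under an affine substitution, non-linear monomials arise only from non-linear monomials. So further applications of Lemma~\ref{lem:step} preserve \eqref{eq:linear}, with $\mu$ the current quality.

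\emph{Step 2: Distant positions.}
Replace the variable by $x_0+x_1$. Give $x_0$ the label $1$ and the empty set, and give $x_1$ the label $d$ and the set $[2\ell]\setminus Z$. This is a frame of quality $\mu_1/3$ satisfying \eqref{eq:linear}.

A variable whose set is disjoint from $Z$ can be replaced by variables of label $0$ in boundedly many applications of Lemma~\ref{lem:step}. This follows by induction on its label: apply the lemma once, and then treat the $K$ new variables one after another. Treating one of them does not change the labels of the others. Doing this for $x_1$ gives a frame of constant quality $\mu_2$, which we call the \emph{intermediate frame}. In it, all labels except that of $x_0$ are $0$. Let $h_0$ and $\sigma_0$ belong to $x_0$ in this frame.

\emph{Step 3: Nearby positions.}
Put $\zeta=\mu_2/(10d)$. For $i_*\le i\le i_*+\zeta L$ and $t\in[N^{2\zeta}]$, we have
\[
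tq^{-i}=q^{-i_*}+(t-q^{i-i_*})q^{-i}\in\Xi(\mu_2).
\]
By Lemma~\ref{lem:random} and the Erd\H os--Tur\'an inequality, the discrepancy of $(\sigma_0z/q^i)_{z\in[N^\zeta]}$ modulo $1$ has expectation $O(N^{-c_3})$, for some $0<c_3\le\zeta$.

Put $\eps=c_3/10$. By \eqref{eq:linear}, we may give $x_0$ the set $\{i\in Z:|i-i_*|\ge\eps L\}$. Apply Lemma~\ref{lem:step} to $x_0$. We get the \emph{final frame} $(y;h_1,\dots,h_k)$, of quality $\mu_3\le\eps$, to which $\Phi$ and $\sigma_1,\dots,\sigma_k$ refer from now on. All its labels are $0$, and its sets cover all $i\in[2\ell]$ with $|i-i_*|\ge\eps L$.

Put $X=N^{\mu_3/(10d)}$. As before, the discrepancy of each sequence $(\sigma_ax/q^{i_*})_{x\in[X]}$ has expectation $O(N^{-c_4})$. We choose $\eta=\min(c_4/2,\mu_3/10)$.

Let $x\in[X]^k$ and $z\in[N^\zeta]$ be uniform and independent of everything so far. Set
\[
v(x,z)=y+h\cdot x+h_0z,\qquad\Lambda(x,z)=\Phi(0)+\sigma_0z+\sum_{a=1}^k\sigma_ax_a .
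\]
In the intermediate frame, the point $v(x,z)$ has coordinates $O(N^\zeta)$. We need three facts.
\begin{itemize}
\item[(a)] The laws of $(u,u',v(x,z))$ and $(u,u',v)$ differ by $O(N^{-c})$. Indeed, the coordinate $x_0$ is $z$ plus a shift $O(N^{4\eps})$ that is independent of $z$. Drop the shift and use (F1) for the intermediate frame.
\item[(b)] For $i\in Z$, we have $Q(v(x,z))\equiv\Lambda(x,z)+O(q^iN^{-\mu_2/2})\pmod{q^i}$, also if some $x_a$ is $0$. Indeed, the difference is an integer combination of the non-linear coefficients of the intermediate frame, with multipliers $O(N^{d\zeta})$.
\item[(c)] For $i\in I_a$, setting $x_a=0$ changes $Q(v(x,z))$ modulo $q^i$ by at most $q^iN^{-\mu_3/2}$. For $i\notin Z$, this follows from (F3) for the intermediate frame. For $i\in Z$, it follows from (b) and (F3) for the final frame.
\end{itemize}

\emph{Step 4: Removing the factors.}
Consider a block $[i',i)$ with $i\in I_a$. The change in (c) is an integer of modulus at most $q^{i'}N^{-\mu_3/3}$. It does not alter the value of the block unless $q^{i'}\ge N^{\mu_3/3}$ and $\|Q(v(x,z))/q^{i'}\|\le N^{-\mu_3/3}$.

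The remaining blocks have their upper ends within $\eps L$ of $i_*$. They form an interval $[i^-,i^+)$ of length at most $3\eps L$, which contains the block of $F_*$. Let $G$ be the product of their factors. By (b) with $i=i^+$, we have $G(Q(v(x,z)))=G(\Lambda(x,z))$ unless $\|Q(v(x,z))/q^{i^-}\|\le N^{-\mu_2/4}$.

There are $O(L)$ blocks. By (a) and Lemma~\ref{lem:carry}, outside an event of probability $O(N^{1-c}/(UV))$,
\[
F(Q(v(x,z)))=G(\Lambda(x,z))\prod_{a=1}^kf_a(x,z),
\]
where $|f_a|\le1$ and $f_a$ does not depend on $x_a$. Write the absolute value in the proposition as multiplication by a unimodular function of $(u,u')$. Then (a), (CS) and H\"older's inequality bound its left-hand side by $B^{1/2^k}+O(N^{1-c}/(UV))$, where
\[
B=\E\prod_{\omega\in\{0,1\}^k}\mathsf C^{|\omega|}G\bigl(\Lambda(x^0,z)+\omega\cdot H\bigr),\qquad H_a=\sigma_a(x_a^1-x_a^0).
\]

\emph{Step 5: The Gowers norm.}
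The product in $B$ is a step function of $\sigma_0z/q^{i^+}$ modulo $1$, with $O(N^{3\eps})$ steps. By Koksma's inequality, we may replace $\Lambda(x^0,z)$ by an independent uniform residue $y'$ modulo $q^{i^+}$, at a cost of $O(N^{3\eps-c_3})$.

Let $[i,i_*)$ be the block of $F_*$ and $W=q^{i_*-i}$. Fix $H$ and all digits of $y'$ outside this block, and let $v'$ be the value of the block. Consider $y'+\omega\cdot H$ as $v'$ varies. Its digits below $i$ are constant. Its digits from $i_*$ on change at most once. Its block $[i,i_*)$ has the value
\[
v'+\omega\cdot\overline H+r_\omega\pmod W,\qquad\overline H_a=\floor{H_a/q^i}\bmod W,
\]
with carries $0\le r_\omega\le k$ that do not depend on $v'$. We split the range of $v'$ into $O(1)$ intervals on which the other factors are constant. By (CS), the mean over $v'$ is
\[
\ll\sum_{(r_\omega)}\Bigl\|\prod_\omega\mathsf C^{|\omega|}F_*(\,\cdot+\omega\cdot\overline H+r_\omega)\Bigr\|_{U^2},
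\]
where the sum runs over all $O(1)$ possible carry patterns.

Outside a set of frames of probability $O(N^{-c_4/2})$, all $k$ discrepancies of the final frame are at most $N^{-c_4/2}\le1/W$. Given such a frame, the $\overline H_a$ are independent, and each takes any given value with probability $O(1/W)$. So, up to a constant factor, we may average over all $\overline H\in(\Z/W\Z)^k$. By (CS), the mean fourth power of each $U^2$-norm above is at most $\|F_*\|_{U^{k+2}}^{2^{k+2}}$. Hence $B\ll\|F_*\|_{U^{k+2}}^{2^k}+N^{-c}$. This proves the proposition, with $k+2$ in place of $k$, and therefore Theorem~\ref{thm:blocks}.\qed

\section{Asymptotic Distribution --- Proof of Theorem~\ref{thm:main}}\label{sec:dist}

We first estimate the Gowers norms of the factors that come from a transducer. Next, we construct a model $Y$ for $P(n)$ and show that $\T(Y)$ and $\T(P(n))$ have almost the same moments. The theorem is then read off from the model.

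Fix $\kappa=1/(100d^2)$, and take $k$ and $\eta\le\kappa$ from Theorem~\ref{thm:blocks}. Until Section~\ref{sec:weights}, a prime $n$ is chosen with probability proportional to $\log n$.

\subsection{Gowers Norms of the Factors}
For a state $s$ and $0\le v<q^w$, let $s\cdot v$ be the state reached by reading all $w$ digits of $v$, including leading zeros. Let $o_s(v)$ be the sum of the outputs of these $w$ transitions.

\begin{lemma}\label{lem:twist}
Let $b_j>0$, $s,s'\in\cC_j$ and $f_t(v)=1_{s\cdot v=s'}\,e^{\ii to_s(v)}$. There is $t_0>0$ such that $\|f_t\|_{U^k}\ll e^{-ct^2w}$ for real $|t|\le t_0$. If the outputs are integers, there is an integer $\Delta\ge1$ such that, for all real $t$,
\[
\|f_t\|_{U^k}\ll\exp\bigl(-c\|\Delta t/(2\pi)\|^2w\bigr).
\]
\end{lemma}
\begin{proof}
Following an idea of Konieczny \cite{Kon}, consider a transducer that reads the digits of $(v,h_1,\dots,h_k)$. It stores the carries of the $2^k$ sums $v+\omega\cdot h$ and runs a copy of $\cC_j$ on each sum. It outputs the sum of their outputs with signs $(-1)^{|\omega|}$. Let $M(t)$ be its transition matrix, with a transition of output $o$ weighted by $q^{-k-1}e^{\ii to}$. Then $\|f_t\|_{U^k}^{2^k}\le\|M(t)^w\|_\infty$ in the row sum norm.

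For uniform input and any initial carries, the $2^k$ sums are uniform and pairwise independent modulo $q^w$. So from every state, the output on $w$ digits has variance $2^kb_jw+O(1)$.

Consequently, each final component of the new transducer contains two closed walks of equal length, at the same state, with different outputs. Otherwise, the output of closed walks at that state would be proportional to their length, and the variance would be bounded (compare \cite{HKW}).

Hence there is $p$ such that, from each state $\sigma$, two words of length $p$ lead to the same state with outputs differing by some $\Delta_\sigma\ne0$. This gives
\[
\|M(t)^p\|_\infty\le1-c\min_\sigma\|\Delta_\sigma t/(2\pi)\|^2 .
\]
Both claims follow, with $\Delta$ a common multiple of the $\Delta_\sigma$ in the second.
\end{proof}

For integer outputs, fix one $\Delta$ that works for all $j$ with $b_j>0$. Let $\mathcal A$ be the underlying automaton of $\T$, enlarged so that it also records the output sum modulo $\Delta$. The symbol $t_*$ will denote an element of $(2\pi/\Delta)\Z$. For other outputs, $\mathcal A$ is the underlying automaton and $t_*=0$.

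\begin{lemma}\label{lem:structure}
There is $m\ge1$ coprime to $q$ with the following property. For states $s,s'$ of $\mathcal A$ and $1\le g\le w/2$, we can write
\[
1_{s\cdot v=s'}=A(v)+B(v)\qquad(0\le v<q^w).
\]
Here $A(v)=O(1)$ depends only on $v\bmod m$ and the lowest and highest $g$ digits of $v$, and $\|B\|_{U^k}\ll q^{-cg}$.
\end{lemma}
\begin{proof}
By \cite[Theorem~C]{BKM}, every $q$-automatic sequence is a sum $a_{\rm str}+a_{\rm uni}$ of the following kind. The $U^k$-norm of $a_{\rm uni}$ on $[0,X)$ is $O(X^{-c})$. The sequence $a_{\rm str}$ is a function of a periodic sequence with period coprime to $q$ and of two sequences computed by automata with a reset word. These two automata work in a base that is a power of $q$ and read in opposite directions.

Apply this to the automatic sequence whose value at $q^w+v$ is $1_{s\cdot v=s'}$. For all but a proportion $O(q^{-cg})$ of the $v$, the reset words occur within the lowest and the highest $g$ digits, respectively. Let $A(v)=a_{\rm str}(q^w+v)$ for these $v$, and $A(v)=0$ otherwise. The exceptional set contributes $O(q^{-cg})$ to $\|B\|_{U^k}$.

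To bound the contribution of $a_{\rm uni}$, cut $[0,q^w)$ into $O(1)$ intervals short enough for cubes modulo $q^w$ to lift to $\Z$. Restriction to an interval costs only a fixed power of the Gowers norm \cite[Section~2]{BKM}.
\end{proof}

\subsection{The Model}
Let $z$ be Haar distributed on $\Z/m\Z\times\Z_q$ in the integer case, and on its unit group in the prime case.

\begin{lemma}\label{lem:balls}
There are random integers $J\ge1$ and $0\le\varrho<mq^J$ with the following properties. Given $(J,\varrho)$, the value $P(z)$ is uniform on the class of $\varrho$ modulo $mq^J$. The lowest $J$ digits of $\varrho$ lead $\T$ to a final component. Finally, $\PP(J>i)\ll q^{-ci}$.
\end{lemma}
\begin{proof}
The two coordinates of $z$ are independent, so it suffices to consider the one in $\Z_q$. Let $i\ge1$ be minimal with $v_p(P'(z))<iv_p(q)$ for all primes $p\mid q$, where $v_p$ is the $p$-adic valuation. This index is determined by $z\bmod q^i$. It has an exponential tail because $P'\ne0$.

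By Hensel's lemma, $P$ maps the uniform measure on $z+q^i\Z_q$ to the uniform measure on $P(z)+q^iP'(z)\Z_q$. The latter set is a union of classes modulo $q^{2i}$. Condition on the class, and then reveal further digits until $\T$ is in a final component. These digits are uniform, so their number has an exponential tail.
\end{proof}

In particular, $\sum_j\lambda_j=1$. Let $\mathsf U$ be uniform on $[0,1]$. Let $\vartheta$ equal $1$ with probability $1/d$, and have the law of $\mathsf U^d$ otherwise. Take $\mathsf U$, $\vartheta$ and $(J,\varrho)$ to be independent. Then $\vartheta\mathsf U$ has the law of $\mathsf U^d$, since both have $r$-th moment $1/(1+dr)$. Define
\[
Y=\varrho+mq^Jn',\qquad n'\text{ uniform on }\{0,\dots,M-1\},\qquad M=\Bigl\lceil\frac{\vartheta P(N)}{mq^J}\Bigr\rceil.
\]
We condition on $J\le L/4$ and $\vartheta\ge N^{-1/4}$, which fails with probability $O(N^{-c})$. Then $M\ge N^{1/3}$ and $Y<q^\ell$.

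Let $s$ be the state of $\mathcal A$ after the lowest $J$ digits of $\varrho$. For $n'\ge1$, we have
\begin{equation}\label{eq:split}
\T(Y)=o+\T'(n'),
\end{equation}
where $o=O(J)$ is the output on these digits. The transducer $\T'$ computes the digits of $\floor{\varrho/q^J}+mn'$, using a carry less than $m$, and feeds them to $\T$ from the state $s$. Its final output accounts for the last carry.

Only finitely many transducers $\T'$ occur. As $\gcd(m,q)=1$, uniform digits of $n'$ produce uniform digits, whatever the carry. So if $s$ lies over $\cC_j$, all final components of $\T'$ have the constants $a_j$ and $b_j$.

Put $w=\floor{\eta L}$. For $0\le y<q^\ell$, write $y_i$ for its digits and $s_i(y)$ for the state of $\mathcal A$ after $i$ digits. Let $E_j$ be the event that $s_{\ell-w}(y)$ lies over $\cC_j$. For $y=Y$, it has probability $\lambda_j+O(N^{-c})$.

\begin{lemma}\label{lem:model}
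There is $t_0>0$ such that, for $y=Y$ and real $|t|\le t_0$,
\begin{multline}\label{eq:char}
\E\bigl(1_{E_j}e^{\ii t_*\T(y)}e^{\ii t(\T(y)-a_j\cL)}\bigr)
=\E\bigl(1_{E_j}e^{\ii t_*\T(y)}\bigr)e^{-b_j\cL t^2/2}\\
+O\bigl((|t|+L|t|^3)e^{-cb_jLt^2}+L^{-3}\bigr).
\end{multline}
Moreover, $\E(1_{E_j}|\T(Y)-a_j\cL|^r)\ll(CrL)^{r/2}$ for $1\le r\le t_0^2L$.
\end{lemma}
\begin{proof}
Let $M(t)$ be the transition matrix of $\T'$ with weights $q^{-1}e^{\ii t\cdot\text{output}}$. By \cite[Sections~2.3 and~3.1]{HKP}, for complex $t$ near $0$,
\[
M(t)^i=\sum_\iota\zeta_\iota^ie^{if_\iota(t)}\Pi_\iota(t)+O(e^{-ci}),\qquad f_\iota(t)=\ii a_jt-\tfrac12b_jt^2+O(|t|^3).
\]
The sum is finite, the $\zeta_\iota$ are roots of unity, and the $\Pi_\iota$ are analytic.

Partition $[1,M)$ according to the digits of $M$ into intervals $[xq^i,(x+1)q^i)$ with $x\ge1$, using $O(1)$ intervals for each $i$. Condition on $J$, $\varrho$, $\vartheta$ and the interval that contains $n'$. The variable $R=1+|\cL-i|$ has an exponential tail. By \eqref{eq:split}, $\T(Y)$ is the output of $\T'$ on $i$ uniform digits, plus a term $O(R)$ determined by the state reached. That state also determines $e^{\ii t_*\T(Y)}$.

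Insert the expansion of $M(t)^i$. For real $t$ and $i\ge L/8$, the conditional expectation equals $e^{-b_j\cL t^2/2}$ times its value at $t=0$, up to
\[
O\bigl((R|t|+L|t|^3)e^{-cb_jLt^2}+N^{-c}\bigr).
\]
The cases $i<L/8$ and $n'=0$ have probability $O(N^{-c})$. Averaging gives \eqref{eq:char}.

For imaginary $t$, the same expansion bounds the conditional expectation by $O(\exp(C|t|R+C|t|^2L))$. For small $t_0$, the average of this bound is $O(\exp(C|t|^2L))$. Taking $t=\pm\ii\sqrt{r/L}$ gives the moment bound.
\end{proof}

\subsection{Comparison with the Model}
Put $\ell_0=\lceil2\kappa L\rceil$ and $\ell_1=(2d+2)\ell_0$, so that $q^{\ell_1}\le N^{1/(10d)}$.

\begin{lemma}\label{lem:ends}
The laws of $(y\bmod mq^{\ell_1},\floor{y/q^{\ell-\ell_1}})$ for $y=P(n)$ and for $y=Y$ differ in total variation by $O(N^{-c})$ in the integer case, and by $O(\exp(-L^{1/5}))$ in the prime case.
\end{lemma}
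\begin{proof}
We compare both with the law of $(P(z)\bmod mq^{\ell_1},\floor{P(N)\mathsf U^d/q^{\ell-\ell_1}})$. For $Y$, discard the event $J>\ell_1$ and use the definition.

For $P(n)$, replacing $P(n)$ by $P(N)(n/N)^d$ alters the second coordinate for $O(q^{\ell_1}N^{1-1/d})$ values of $n$. Split $[N^{9/10},N]$ into intervals of length about $N^{3/4}$. The second coordinate is constant on all but $O(q^{\ell_1})$ of them. It remains to see that $n$ is equidistributed modulo $mq^{\ell_1}$ in each interval, in the reduced classes in the prime case.

For integers, this is clear. For primes, we use the following consequence of \cite[Corollary~3.1 and (3.2)]{TZ}, where $\phi$ is Euler's function. Let $q'$ be large, with all prime factors in a fixed finite set. If $\gcd(a,q')=1$ and $\phi(q')x^{3/5}\le h<x$, then
\[
\sum_{\substack{x-h<p\le x\\p\equiv a\bmod q'}}\log p=\frac h{\phi(q')}\bigl(1+O(\exp(-(\log x)^{2/9}))\bigr).\qedhere
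\]
\end{proof}

\begin{lemma}\label{lem:minor}
Let $0\le\ell'\le\ell_0$, and let $G(y)$ be a function of $y\bmod q^{\ell'}$ and $\floor{y/q^{\ell-\ell'}}$ with $|G|\le1$. Let $\theta\in\R$ and $N^{-c}\le\delta\le L^{-C}$. If $|\E\,G(y)e(\theta y)|\ge\delta$ for $y=P(n)$ or $y=Y$, then some $l\in[\delta^{-C}]$ satisfies
\[
\|lq^{d\ell'}\theta\|\le\delta^{-C}q^{2d\ell'}N^{-d}.
\]
\end{lemma}
\begin{proof}
For $Y$, discard the event of probability at most $\delta/4$ on which $q^J>\delta^{-C}$ or $\vartheta<\delta^C$. Up to another $\delta/4$, the rest splits into progressions with difference $mq^{J+\ell'}$ and at least $\delta^CN^dq^{-2\ell'}$ terms, on which $G$ is constant. Summing the geometric series gives the claim with $l=mq^J$.

For $P(n)$, put $f(n)=G(P(n))e(\theta P(n))$ and $U_0=\delta^{-C'}$ with $C'$ large. Some sum as in \eqref{eq:box} exceeds $\delta^3N$. This follows from Lemma~\ref{lem:vaughan} in the prime case; in the integer case, take $U=1$. In particular, $UV\ge\delta^3N$.

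Replace $v$ by $v+q^{\ell'}x$ and average over $x\in[X]$, where $X=c\delta^3Vq^{-2\ell'}$. For each $u$, the value $G(P(u(v+q^{\ell'}x)))$ is independent of $x$, except for $O(q^{2\ell'}X)$ values of $v$. So for some $v$ and some weights $|\alpha'_u|\le1$,
\[
\bigl|\E_{u,x}\,\alpha_u'\beta_{v+q^{\ell'}x}\,e\bigl(\theta P(u(v+q^{\ell'}x))\bigr)\bigr|\gg\delta^3 .
\]
The coefficient of $u^dx^d$ in the phase is $p_dq^{d\ell'}\theta$. If $U<U_0$, then $\beta=1$; fix $u$ and apply (W) in $x$. Otherwise, remove both weights by (CS) and apply (W) in the resulting four variables. As $UX\gg\delta^6Nq^{-2\ell'}$, the claim follows in both cases.
\end{proof}

Call a function \emph{$r$-marked} if it has the form
\[
F(y)=\psi\bigl(s_{\ell-w}(y),\floor{y/q^{\ell-w}}\bigr)\prod_{i\in I}\psi_i(s_i(y),y_i),
\]
where $I\subseteq[0,\ell-w)$ has at most $r$ elements and all factors are bounded by $1$.

\begin{proposition}\label{prop:compare}
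If $F$ is $r$-marked and $1\le r\le L^{1/20}$, then
\[
\E F(P(n))-\E F(Y)\ll\exp(-L^{1/8}).
\]
In the integer case with $r\le2$, the difference is $O(N^{-c})$.
\end{proposition}
\begin{proof}
Take $g=\floor{L^{1/7}}$ for the first claim, and $g=\floor{c'L}$ with $c'$ small for the second. We show that the difference is $O(L^CC^rq^{-cg})$.

\emph{Removing the uniform parts.}
Cut $[0,\ell)$ at $\ell_0$, $\ell-\ell_0$ and $\ell-w$, at the multiples of $w$ below $\ell-w$, and on both sides of each digit in $I$. Summing over the states at the cuts writes $F$ as a sum of $O(C^r)$ block products, each with $O(r)$ blocks. On a block inside $[\ell_0,\ell-\ell_0)$ of length at least $2g$, the factor is some $1_{s\cdot v=s'}$. We replace these factors, one at a time, by the functions $A$ of Lemma~\ref{lem:structure}.

Each error term is a product with one factor $B$. For $P(n)$, its mean is $O(L^CC^rq^{-cg})$ by Theorem~\ref{thm:blocks}. For $Y$, discard the events $J>\ell_0$ and $\vartheta<q^{-\ell_0/2}$, and the last incomplete interval of length $q^{\ell-\ell_0}$ in the range of $Y$. This costs $O(N^{-c})$ in probability. Given $J$, $\varrho$, $\vartheta$ and all other digits, the value of the block is then uniform on a residue class modulo $m$. Expanding this class in characters shows that the mean of $B$ is $O(\|B\|_{U^2})=O(q^{-cg})$.

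\emph{Fourier expansion.}
Each remaining product has the form $G(y)G'(y)$. Here $G$ is as in Lemma~\ref{lem:minor} with $\ell'=\ell_0$. The function $G'=O(C^r)$ depends on $O(r)$ residues $\floor{y/q^i}\bmod mq^{2g}$ with $\ell_0\le i\le\ell-\ell_0$. Indeed, the value $\floor{y/q^i}-q^{i'-i}\floor{y/q^{i'}}$ of a block modulo $m$ is determined by two such residues.

View $G'$ as a step function of the points $y/(mq^{i+2g})$ modulo $1$, and replace it by its Fej\'er mean of degree $q^{5g}$ in every variable. The error is $O(C^rq^{-g})$ unless $\|y/q^i\|\le q^{-g}$ for one of the $i$. That event has probability $O(rq^{-g/2})$ for both $P(n)$ and $Y$. This follows from the Erd\H os--Tur\'an inequality and Lemma~\ref{lem:minor} with $\ell'=0$, $\delta=q^{-g}$ and $\theta=t/q^i$, $t\in[q^g]$.

We are left with $q^{O(rg)}$ terms $G(y)e(\theta y)$, with coefficients $O(C^r)$ and
\[
\theta=\sum_i\frac{t_i}{mq^{i+2g}},\qquad|t_i|\le q^{5g}.
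\]
Put $\delta=q^{-C'rg}$ with $C'$ large. Terms whose two means are both less than $\delta$ in modulus are negligible.

\emph{The remaining frequencies.}
For any other term, Lemma~\ref{lem:minor} gives $l\le q^{O(rg)}$ with $\|lq^{d\ell_0}\theta\|\le q^{(2d+1)\ell_0}N^{-d}$. There is an interval $(i_1,i_2)\subseteq[d\ell_0,(d+1)\ell_0]$, with integer end points and of length $\gg L/r$, that contains none of the exponents $i+2g$. By our choice of $g$, this length exceeds a large multiple of $rg$.

Split $\theta=\theta_1+\theta_2$ at this interval. Then $mq^{i_1}\theta_1\in\Z$ and $|\theta_2|\ll rq^{5g-i_2}$, so that $lmq^{i_1}|\theta_2|<1/2$. Therefore
\[
lmq^{i_1}|\theta_2|=\|lmq^{i_1}\theta\|\le mq^{i_1-d\ell_0}\|lq^{d\ell_0}\theta\|,
\]
and hence $|\theta_2|\le q^{(2d+1)\ell_0}N^{-d}$. So, up to $O(q^{-\ell_0})$, the term $G(y)e(\theta y)$ is a function of the pair in Lemma~\ref{lem:ends}. The errors from that lemma remain $O(q^{-g})$ after multiplication by $q^{O(rg)}$. For the first claim, this uses $\frac1{20}+\frac17<\frac15$.
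\end{proof}

\subsection{Moments}
For both $P(n)$ and $Y$, the event $y<q^{\ell-w}$ has probability $O(N^{-c})$. Outside it, $\T(y)$ is a sum of $\ell-w$ bounded functions of $(s_i(y),y_i)$ and one function, of size $O(L)$, of $s_{\ell-w}(y)$ and $\floor{y/q^{\ell-w}}$. These last two quantities also determine $1_{E_j}$ and $e^{\ii t_*\T(y)}$. Expanding the power and using Proposition~\ref{prop:compare}, we see that the means of
\begin{equation}\label{eq:moments}
1_{E_j}e^{\ii t_*\T(y)}(\T(y)-a_j\cL)^r
\end{equation}
for $P(n)$ and $Y$ differ by $O(\exp(-L^{1/9}))$, for $0\le r\le3\log^3L$. In the same way, the first two moments of $\T(P(n))$ and $\T(Y)$ differ by $O(\exp(-L^{1/9}))$, and by $O(N^{-c})$ in the integer case.

Now apply \cite[Theorem~1]{HKP} to $\T'$ in \eqref{eq:split}. The mean and the variance of $\T'(n')$ are
\[
a_j\log_qM+\Psi'(\log_qM)+O(M^{-c}),\qquad b_j\log_qM+\Psi''(\log_qM)+O(M^{-c}).
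\]
The functions $\Psi'$ and $\Psi''$ are continuous, $\Psi'$ is H\"older continuous, and there is an integer period $p$ common to all $\T'$.

The mean and the variance change by $O(M^{-1}\log^2M)$ when $M$ increases by $1$. So both fluctuations change by $O(M^{-c})$ between consecutive integers $M$. Using this at the scales $q^{pi}M$, $i\ge0$, shows that they change by $O(M^{-c})$ on all of $[M-1,M]$. We may therefore replace $\log_qM$ by $\cL+\log_q\vartheta-J-\log_qm$.

Given $(J,\varrho,\vartheta)$, the mean of $\T(Y)$ is thus $a_j\cL+\Theta_1(\cL)+O(N^{-c})$, and its variance is $b_j\cL+\Theta_2(\cL)+O(N^{-c})$. The random functions $\Theta_1$ and $\Theta_2$ are $p$-periodic and continuous. They are bounded by $O(J+|\log\vartheta|)$, which has an exponential tail, and $\Theta_1$ is uniformly H\"older continuous.

Averaging gives the formula for the mean with $\Psi_1=\E\Theta_1$, the expectation being taken without the conditioning on $J$ and $\vartheta$. If the $a_j$ are equal, the law of total variance gives the formula for the variance with $\Psi_2=\E(\Theta_2+\Theta_1^2)$. Otherwise, it gives $(\sum_j\lambda_ja_j^2-e_{\T,P}^2)\cL^2+O(L)$, with a positive leading coefficient.

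\subsection{Limiting Distribution}

\begin{lemma}\label{lem:char}
Formula \eqref{eq:char} holds for $y=P(n)$ and $|t|\le L^{-1/2}\log L$. If $b_j>0$, it holds for all $|t|\le t_0$. If, in addition, the outputs are integers, then for all real $t$,
\begin{equation}\label{eq:decay}
\E\bigl(1_{E_j}e^{\ii t\T(P(n))}\bigr)\ll L^C\exp\bigl(-c\|\Delta t/(2\pi)\|^2L\bigr)+L^{-3}.
\end{equation}
\end{lemma}
\begin{proof}
Let $|t|\le L^{-1/2}\log L$. Expand $e^{\ii t(\T(y)-a_j\cL)}$ by Taylor's formula, with a remainder of even order $r=2\lceil\log^3L\rceil$. By Lemma~\ref{lem:model} and the comparison of \eqref{eq:moments}, the remainder contributes $O((Ct^2L/r)^{r/2}+L^{-3})=O(L^{-3})$ for both $P(n)$ and $Y$. The Taylor polynomials have the same mean up to $O(L^{-3})$. So \eqref{eq:char} carries over from $Y$ to $P(n)$.

Now let $b_j>0$. Cut $[0,\ell)$ at $\ell-w$ and at the smaller multiples of $w$, and choose a block $[i,i+w)\subseteq[L/3,L/2]$. For $Y$, the state of $\T$ at position $i$ always lies in a final component. By Proposition~\ref{prop:compare}, the same holds for $P(n)$ with probability $1-O(L^{-3})$. On $E_j$, that component is $\cC_j$.

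Sum over the states of $\T$ at the cuts. Up to an event of probability $O(L^{-3})$, this writes $1_{E_j}e^{\ii t\T(y)}$ as a sum of $O(1)$ block products whose factor on $[i,i+w)$ is some $f_t$. Theorem~\ref{thm:blocks} and Lemma~\ref{lem:twist} give \eqref{eq:decay}. For arbitrary outputs, they give the bound $O(L^Ce^{-ct^2L}+L^{-3})$ for $|t|\le t_0$.

Decrease $t_0$ so that $t_0\le\pi/\Delta$ in the case of integer outputs. For $L^{-1/2}\log L\le|t|\le t_0$, the left-hand side and the main term of \eqref{eq:char} are then both $O(L^{-3})$.
\end{proof}

By Proposition~\ref{prop:compare}, the event $E_j$ has probability $\lambda_j+O(L^{-3})$ for $P(n)$. So these events cover everything up to $O(L^{-3})$. Take $t_*=0$ in Lemma~\ref{lem:char}. If the $a_j$ are equal, the choice $t=\tau/\sqrt{\cL}$ with $\tau$ fixed proves the convergence in distribution.

If all $b_j$ are positive, the characteristic functions of $\T(P(n))$ and of the Gaussian mixture differ by
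\[
O\bigl((|t|+L|t|^3)e^{-cLt^2}+L^{-3}\bigr)\qquad(|t|\le t_0).
\]
They also differ by $O(L|t|)$, which we use for $|t|\le L^{-2}$. The density of the mixture is $O(L^{-1/2})$. The Berry--Esseen smoothing inequality on $[-t_0,t_0]$ now bounds the difference of the distribution functions by $O(L^{-1/2})$.

\subsection{Removing the Weights}\label{sec:weights}
We have
\[
\frac1{\log p}=\frac1{\log N}+\int_p^N\frac{dx}{x\log^2x}.
\]
So the uniform measure on the primes up to $N$ is a mixture of the weighted measures on the primes up to $N'\le N$. By Chebyshev's bounds, the mixing measure gives mass $O(e^{-x}/L+N^{-1/3})$ to $N'<Ne^{-x}$, for every $x\ge0$. We discard $N'<\sqrt N$.

Replacing $N$ by $N'=Ne^{-x}$ changes $\cL$ by $O(x+1)$. It changes the Gaussian distribution functions by $O((x+1)L^{-1/2})$ and their densities by $O((x+1)/L)$. Hence the formulas for the mean and, if the $a_j$ are equal, for the variance acquire an error $O(1/L)$. The other assertions remain unchanged. This completes the proof of Theorem~\ref{thm:main}.\qed

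\section{Local Limit Law --- Proof of Theorem~\ref{thm:local}}\label{sec:local}

By Section~\ref{sec:weights}, we may again weight the primes by $\log p$. Up to probability $O(L^{-3})$, the event $E_j$ coincides with the event that the path ends in $\cC_j$. Fourier inversion gives
\[
\PP\bigl(E_j,\ \T(P(n))=h\bigr)=\frac1{2\pi}\int_{\R/2\pi\Z}\E\bigl(1_{E_j}e^{\ii t\T(P(n))}\bigr)e^{-\ii th}\,dt.
\]
By \eqref{eq:decay}, the points at distance more than $t_0$ from $(2\pi/\Delta)\Z$ contribute $O(L^{-3})$. Around each $t_*=2\pi a/\Delta$, we insert \eqref{eq:char}, which holds by Lemma~\ref{lem:char}. Its error term has integral $O(1/L)$. The main terms add up to
\[
\varphi_{a_j\cL,\,b_j\cL}(h)\sum_{a=0}^{\Delta-1}\E\Bigl(1_{E_j}\,e\Bigl(\frac{a(\T(P(n))-h)}\Delta\Bigr)\Bigr)+O(L^{-3})
=\Delta\pi_j(h)\varphi_{a_j\cL,\,b_j\cL}(h)+O(L^{-3}).
\]
Summing over $j$ proves the theorem.\qed

\begin{proof}[Proof of Corollary~\ref{cor:digits}]
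For the sum of digits, we may take $\Delta=q-1$ in Lemma~\ref{lem:twist}. To see this, first read zeros until all carries vanish. Then read either zeros or the digits of $v=1$, $h_a=(q-1)q^{a-1}$, padded to length $k+1$. Both words end with all carries equal to $0$. We have
\[
s_q(1+\omega\cdot h)=1+(q-1)|\omega|-(q-1)\sum_{r=1}^k\omega_1\cdots\omega_r .
\]
As $k\ge2$, the two alternating sums are $0$ and $\pm(q-1)$.

Since $s_q(y)\equiv y\pmod{q-1}$, the first claim follows from Theorem~\ref{thm:local}. For the second, note that $e(as_q(y)/m)$ is a block product and that $(q-1)a/m\notin\Z$ for $0<a<m$. By Theorem~\ref{thm:blocks}, Lemma~\ref{lem:twist} and Section~\ref{sec:weights}, its mean along $P$ is $O(N^{-\xi})$. Summing over $a$ completes the proof.
\end{proof}

\end{document}
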